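# Isotopic Albert algebras are classified by the invariant $f_5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of any characteristic, two isotopic Albert algebras are isomorphic if and only if their invariants $f_5$ agree. This settles two questions of Petersson and Thakur: every quasi-homogeneous Albert algebra is homogeneous, and a homogeneous Albert division algebra need not be a first Tits construction. We determine the fields over which all Albert algebras are homogeneous. We also deduce that every group of type $F_4$ is $R$-trivial.

## 1. Introduction

An Albert algebra $J$ over a field $k$ has three invariants: Pfister forms $f_3(J)$ and $f_5(J)$, and a class $g_3(J)$ modulo 3. Passing to an isotope $J^{(p)}$ preserves $f_3$ and $g_3$, but may change $f_5$. Following Petersson and Thakur [PT], call $J$ *homogeneous* if all its isotopes are isomorphic, and *quasi-homogeneous* if they all have the same invariants.

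### Previous results

Reduced Albert algebras are classified by $f_3$ and $f_5$ [GPR, 41.21]. Serre and Rost asked whether the three invariants classify all Albert algebras. There are the following partial results in characteristic $\ne 2,3$.

- Algebras with equal invariants become isomorphic over an extension of degree prime to 3 (Rost [Ro]).
- Second Tits constructions from the same algebra with involution $(B,\tau)$ are classified by the invariants (Parimala–Sridharan–Thakur [PST]). If only $B$ is the same, equal $f_3$ and $g_3$ imply isotopy (Thakur [T1]).
- A preprint of Chernousov–Lourdeaux–Pianzola [CLP] gives a positive answer for first Tits constructions, where $f_3$ and $f_5$ vanish.

First Tits constructions are homogeneous (Petersson–Racine [PR1, Cor. 4.9]). Petersson and Thakur prove that they are the only Albert algebras that are homogeneous over every extension field [PT, Cor. 6.5]. They also prove that if all 15-dimensional Freudenthal $k$-algebras are homogeneous, then all Albert $k$-algebras are quasi-homogeneous [PT, Thm. 5.4(a)]. By [PT, Prop. 5.7], this hypothesis means that all 4-fold Pfister forms over $k$ are hyperbolic.

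They leave two questions open [PT, §1, §5.1]. Is every quasi-homogeneous Albert algebra homogeneous? Is every homogeneous Albert division algebra a first Tits construction?

### New results

The field $k$ is arbitrary.

**Theorem A.** *For isotopic Albert $k$-algebras $J$ and $J'$, the following are equivalent:*

1. *$J\cong J'$;*
2. *$f_5(J)\cong f_5(J')$;*
3. *the quadratic trace forms of $J$ and $J'$ are isometric;*
4. *$J$ and $J'$ become isomorphic over an extension of odd degree.*

**Theorem B.** *An Albert algebra $J$ is homogeneous if and only if it is quasi-homogeneous, if and only if $f_5(J^{(p)})$ is hyperbolic for every invertible $p$. All Albert $k$-algebras are homogeneous if and only if all 5-fold Pfister forms over $k$ are hyperbolic.*

This strengthens the conclusion of [PT, Thm. 5.4(a)] and weakens its hypothesis to a necessary and sufficient one.

**Theorem C.**

1. *In every characteristic there are homogeneous Albert division algebras that are not first Tits constructions.*
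2. *There is an explicit one over $k=\mathbb C(X,Y,Z)$, and it remains homogeneous over $k(t)$.*
3. *An Albert algebra over any field $k$ is a first Tits construction if and only if it is homogeneous over $k(s,t)$.*

**Theorem D.** *Every simple algebraic group of type $F_4$ is $R$-trivial.*

For groups coming from division algebras, Theorem D was known for first Tits constructions and in some further cases [ACP2, T4]. To my knowledge the general statement is new.

Theorem A reduces the Serre–Rost question to whether $f_3$ and $g_3$ determine the isotopy class. That question is not settled here.

To prove Theorem A, we join $1$ to $p$ by a rational path along which the quadratic trace of the isotope is constant (§4). The path is found in an auxiliary reduced algebra. A vector bundle argument on $\mathbb P^1$ shows that the isotope itself is constant along any such path (§3).

## 2. Preliminaries

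### Standard facts

General references are [GPR] and [KMRT]; see also [PT, §§2–3].

Write $N$, $\sharp$ and $T$ for the norm, adjoint and bilinear trace of $J$, and $\times$ for the bilinearization of $\sharp$. The quadratic trace is $S(y)=T(1,y^\sharp)$. The isotope $J^{(p)}$ has unit $p^{-1}$, operators $U_yU_p$, norm $N(p)N$ and bilinear trace $T(U_py,z)$. For $c\in k^\times$ and $a\in J^\times$ we have $J^{(cp)}\cong J^{(p)}\cong J^{(U_ap)}$.

**(F1)** An Albert algebra is either a division algebra, meaning that $N$ is anisotropic, or reduced. In the division case $k$ is infinite, every non-scalar element generates a cubic field, and some of these fields are separable.

A reduced algebra has the form $\mathrm{Her}_3(C,\Gamma)$, with $C$ an octonion algebra and $\Gamma=\mathrm{diag}(\gamma_1,\gamma_2,\gamma_3)$. Any elementary idempotent can be taken to be $e_{11}$, and any elementary frame can be taken to be the diagonal one. For $y=\sum(\xi_ie_{ii}+u_i[jl])$, summed over cyclic permutations $(ijl)$,
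$$y^\sharp=\sum\Big(\big(\xi_j\xi_l-\gamma_j\gamma_l\,n_C(u_i)\big)e_{ii}+\big(\gamma_i\overline{u_ju_l}-\xi_iu_i\big)[jl]\Big).\tag{1}$$
Put $\varphi=\langle\gamma_2\gamma_3,\gamma_3\gamma_1,\gamma_1\gamma_2\rangle\otimes n_C$. Then $f_3=n_C$ and $f_5=n_C\perp\varphi$. Reduced algebras are classified up to isotopy by $f_3$, and up to isomorphism by $f_3$ and $f_5$ [GPR, 41.8, 41.21].

**(F2)** There is a unique reduced $k$-algebra $J_{\rm red}$ that becomes isomorphic to $J$ over every field reducing $J$ [PR2]. By definition, $f_3(J)$, $f_5(J)$ and $\varphi(J)$ are those of $J_{\rm red}$. They commute with field extension. The form $f_3(J)$ is an isotopy invariant. It is hyperbolic exactly when $J$ is a first Tits construction [Pe, 4.10].

**(F3)** Throughout, $(B,\tau)$ is a central simple algebra of degree 3 with unitary involution. Its centre $K$ is quadratic étale over $k$, possibly split. Let $H=H(B,\tau)$ be the Jordan algebra of symmetric elements. The algebras $H$ are exactly the forms of $\mathrm{Mat}_3^+$, and every Albert algebra contains one.

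Any inclusion $H\subset J$ identifies $J$ with a second Tits construction $J(B,\tau,u,\mu)=H\oplus Bj$, where $u\in H^\times$, $\mu\in K^\times$ and $N_B(u)=\mu\bar\mu$. The two summands are $T$-orthogonal, and the $H$-component of $(y_0+bj)^\sharp$ is $y_0^\sharp-bu\tau(b)$. This algebra is a division algebra if and only if $H$ is one and $\mu\notin N_B(B^\times)$ [GPR, 46.10].

We use Witt cancellation and the following results on quadratic forms, all valid in every characteristic.

- *Springer's theorem:* anisotropic forms stay anisotropic over extensions of odd degree [EKM, §18].
- *Scharlau's norm principle:* if $q$ is nondegenerate of even dimension and $L/k$ is finite, then $N_{L/k}$ sends similarity factors of $q_L$ to similarity factors of $q$ [EKM, §20].
- *The Hauptsatz:* a nonzero anisotropic form in $I_q^3$ has dimension at least 8 [EKM, §23].
- The nonzero values of a Pfister form are exactly its similarity factors, and an isotropic Pfister form is hyperbolic [EKM, §9].

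Finally, the rational points of a connected reductive group over an infinite field are Zariski dense.

### The forms $Q_x$

For $x\in J$, define a quadratic form on $J$ by
$$Q_x(y)=T(x,y^\sharp).$$
This is the coefficient of $s$ in $N(y+sx)$, and it is linear in $x$. For invertible $x$, put $S_x=\langle N(x)\rangle Q_x$. Thus $S_1=Q_1=S$.

**Lemma 2.1.**

(a) *If $\eta\in \mathrm{GL}(J)$ satisfies $N\circ\eta=\nu N$, then $Q_{\eta x}\cong\langle\nu\rangle Q_x$.*

(b) *The quadratic trace of $J^{(x)}$ is isometric to $S_x$.*

(c) *If $H=H(B,\tau)\subset J$, $x\in H$ and $g\in B^\times$, then $Q_{gx\tau(g)}\cong\langle N(g\tau(g))\rangle Q_x$.*

(d) *If $H=H(B,\tau)\subset J$, there is a reduced Albert algebra $J^0$ on the same vector space, also containing $H$, that has the same forms $Q_x$ as $J$ for all $x\in H_F$ and all fields $F\supset k$.*

*Proof.* (a) Compare the coefficients of $s$ in $N(\eta y+s\eta x)=\nu N(y+sx)$.

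(b) The quadratic trace of $J^{(x)}$ is $N(x)Q_{x^{-1}}$. Apply (a) to $U_x$, which sends $x^{-1}$ to $x$ and has multiplier $N(x)^2$.

(c) Write $J=J(B,\tau,u,\mu)$. For $x\in H$,
$$Q_x(y_0+bj)=T_B(xy_0^\sharp)-T_B\big(x\,bu\tau(b)\big).\tag{2}$$
Substitute $gx\tau(g)$, $gy_0\tau(g)$ and $\tau(g)^\sharp b$ for $x$, $y_0$ and $b$. Both terms are multiplied by $N_B(g)N_B(\tau(g))$.

(d) Put $\mu_0=N_B(\mu u^{-1})=\mu^3/N_B(u)$. Then $\mu_0\bar\mu_0=N_B(u)$, and $J^0=J(B,\tau,u,\mu_0)$ is reduced by (F3). Formula (2) does not involve $\mu$. ∎

Let $\sigma$ be the ternary form $\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1$. The next lemma is essentially known; we include a proof that covers characteristic 2.

**Lemma 2.2.**

(a) *$S\cong\sigma\perp-\varphi(J)$.*

(b) *Isotopic Albert algebras have the same $f_5$ if and only if their quadratic traces are isometric.*

(c) *$f_5(J)$ is hyperbolic if and only if $S$ vanishes on some 4-dimensional subspace.*

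*Proof.* We first prove a cancellation rule. Suppose $\sigma\perp-\varphi\cong\sigma\perp-\varphi'$, where $\varphi,\varphi'\in I_q^3$ have dimension 24. Then $\sigma\perp-\varphi\perp\varphi'$ vanishes on a subspace of dimension 24, so $-\varphi\perp\varphi'$ vanishes on one of dimension 21. The anisotropic part of the latter form has dimension at most 6. By the Hauptsatz, $\varphi\cong\varphi'$.

(a) For reduced $J$, use (1). Otherwise choose $J^0$ as in Lemma 2.1(d), so that $S\cong\sigma\perp-\varphi(J^0)$. Over a cubic subfield $L$ of $J$ we also have $S_L\cong\sigma\perp-\varphi(J)_L$. The cancellation rule over $L$ and Springer's theorem give $\varphi(J^0)\cong\varphi(J)$.

(b) The two algebras have the same $f_3$. So they have the same $f_5$ exactly when they have the same $\varphi$. Now use (a) and the cancellation rule.

(c) A 4-dimensional subspace meets the space of $\varphi$, which has codimension 3. If $S$ vanishes on it, then $\varphi$ is isotropic and $f_5$ is hyperbolic. Conversely, if $f_5$ is hyperbolic, then its subform $\varphi$ of codimension 8 vanishes on a subspace of dimension 8. ∎

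## 3. Rigidity along a rational path

The end of the next proof is a direct argument, in our special case, for the constancy of torsors on a line; compare Raghunathan–Ramanathan [RR].

**Proposition 3.1.** *Let $J$ be an Albert division algebra over $k$, and let $F=k(t)$. Let $x\in J_F$ be regular and nonzero at $t=0$ and $t=1$. If $S_x\cong S_F$, then $J^{(x(0))}\cong J^{(x(1))}$.*

*Proof.* The norm stays anisotropic over $F$, so $A=(J_F)^{(x)}$ is a division algebra.

For a closed point $v$ of $\mathbb P^1_k$, let $F_v$ be the completion, $O_v$ its valuation ring and $k(v)$ its residue field. Call a full $O_v$-lattice in $A\otimes_F F_v$ *good* if it is a unital Jordan subalgebra, is self-dual for $T_A$, and $N_A$ is integral on it. We construct a good lattice $\Lambda_v$ for each $v$.

*Case 1: $x\in J\otimes O_v$ and $N(x)\in O_v^\times$.* Take $\Lambda_v=J\otimes O_v$. It is good because $U_x$ is bijective on it. This case covers all but finitely many $v$, including $0$ and $1$. The other two cases are used for the remaining points.

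*Case 2: $J_{k(v)}$ is a division algebra.* Write $x=cx'$, where $c\in F_v^\times$ and $x'\in J\otimes O_v$ has nonzero reduction. Then $N(x')$ is a unit. Multiplication by $c$ is an isomorphism from the $x$-isotope to the $x'$-isotope. Hence $\Lambda_v=c^{-1}(J\otimes O_v)$ is good.

*Case 3: $J_{k(v)}$ is reduced.* The element $e_{11}+e_{22}$ has norm zero and nonzero adjoint, so it is a smooth zero of $N$ over $k(v)$. By Hensel's lemma $N$ is isotropic over $F_v$. Thus $J_{F_v}$ and $A_{F_v}$ are isotopic reduced algebras with isometric quadratic traces. They are isomorphic by Lemma 2.2(b) and (F1). Let $\Lambda_v$ be the image of $J\otimes O_v$ under an isomorphism.

The lattices $\Lambda_v$ define a vector bundle $\mathcal A$ on $\mathbb P^1_k$ with generic fibre $A$. Write $\mathcal A\cong\bigoplus_{i=1}^{27}\mathcal O(n_i)$. Since $\mathcal A$ is self-dual, $\sum n_i=0$.

Suppose some $n_i>0$. Then there is a nonzero global section $y$ vanishing at $0$. The function $N_A(y)$ is regular on $\mathbb P^1$ and vanishes at $0$, so it is zero. This is impossible in the division algebra $A$.

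Hence all $n_i$ are zero. The global sections of $\mathcal A$ form a Jordan $k$-algebra, and evaluation maps it isomorphically onto the fibres at $0$ and $1$. These fibres are $J^{(x(0))}$ and $J^{(x(1))}$. ∎

## 4. Construction of a path

In this section $k$ is infinite, $J$ is any Albert $k$-algebra, and $L/k$ is a separable cubic field extension.

The first lemma is due to Garibaldi and Petersson [GP, §7]. We include a proof for completeness.

**Lemma 4.1.** *Given embeddings $i,i':L\to J$, there is $\alpha\in\operatorname{Aut}(J)$ such that $i(L)$ and $\alpha i'(L)$ lie in a common subalgebra $H(B,\tau)$.*

*Proof.* The subalgebra generated by two elements $a,b$ is spanned by
$$1,\ a,\ a^\sharp,\ b,\ b^\sharp,\ a\times b,\ a^\sharp\times b,\ a\times b^\sharp,\ a^\sharp\times b^\sharp$$
[GPR, Exc. 33.15]. Write $L=k(\theta)$ and take $a=i(\theta)$, $b=\alpha i'(\theta)$. Invertibility of the $T$-Gram matrix of these nine elements is an open condition on $\alpha$.

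This condition can be met over $\bar k$. Indeed, the diagonal matrices and a cyclic permutation matrix $P$ generate $\mathrm{Mat}_3(\bar k)^+$, because the Peirce components of $P$ and $P^2$ are the six off-diagonal matrix units. By openness, $P$ can be replaced by a matrix with distinct eigenvalues. So two elementary frames generate $\mathrm{Mat}_3(\bar k)^+$, and $\operatorname{Aut}(J_{\bar k})$ is transitive on elementary frames.

By density, some $\alpha$ defined over $k$ meets the condition. Then $a$ and $b$ generate a 9-dimensional cubic Jordan algebra with nondegenerate trace. Over $\bar k$, such an algebra is either $\mathrm{Mat}_3^+$ or the product of $\bar k$ with the Jordan algebra of a quadratic form [GPR, 39.6]. In the second case, two elements generate a subalgebra of dimension at most 4. So the first case holds. ∎

The next lemma rests on a system of orthogonality relations being linear in the diagonal entries. It was suggested by the rationality of pointed forms of the threefold of self-polar triangles of a conic, due to Kuznetsov and Prokhorov [KP].

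**Lemma 4.2.** *Let $L\subset H(B,\tau)$, and let $g\in B^\times$ satisfy $\lambda:=\tau(g)g\in L$. Then there is $h(t)\in B\otimes k(t)$, regular at $0$ and $1$, such that $\lambda(t):=\tau(h(t))h(t)$ lies in $L(t)$ and satisfies $\lambda(0)=1$ and $\lambda(1)=\lambda$.*

*Proof.* Put $E=L\otimes K\subset B$. Let $W$ be its orthogonal complement for the form $T_B(ab)$. Then $B=E\oplus W$, and $W$ is a $\tau$-stable $E$-bimodule. Let $\pi:B\to W$ be the projection, and put $W^+=W\cap H(B,\tau)$. Both $E$ and $W^+$ have dimension 6 over $k$.

For $w\in W$, define the $k$-linear map
$$m_w:E\to W^+,\qquad m_w(d)=\tau(d)w+\tau(w)d .$$
For $h=d+w$ with $d\in E$ and $w\in W$, we have
$$\tau(h)h\in L\iff m_w(d)=-\pi(\tau(w)w).\tag{3}$$
Call $h$ *general* if $m_{\pi(h)}$ is bijective.

We claim that some general $h\in B$ satisfies $\tau(h)h=\lambda$. The solutions of this equation form the coset $\mathbf U(B,\tau)g$, in which $k$-points are dense. So it suffices to find a general solution over $\bar k$.

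There $B=\mathrm{Mat}_3\times\mathrm{Mat}_3^{\rm op}$, the involution exchanges the factors, and we may take $E$ to consist of the pairs of diagonal matrices. The equation for $h=(a,b)$ reads $ba=\lambda$. Take $h=(P,\lambda P^{-1})\in W$, with $P$ a cyclic permutation matrix. The first component of $m_h(D,D')$ is
$$D'P+\lambda P^{-1}D.$$
The two summands occupy disjoint matrix positions, so $m_h$ is injective. This proves the claim.

Apply the claim to $1$ and to $g$. We obtain general $h_0,h_1$ with $\tau(h_0)h_0=1$ and $\tau(h_1)h_1=\lambda$. Put
$$w=(1-t)\pi(h_0)+t\,\pi(h_1),\qquad h(t)=w-m_w^{-1}\big(\pi(\tau(w)w)\big).$$
The determinant of $m_w$ is nonzero at $0$ and $1$, so $h(t)$ is defined and regular there. By (3), $\tau(h(t))h(t)\in L(t)$. By uniqueness of the solution $d$ in (3), $h(0)=h_0$ and $h(1)=h_1$. ∎

Now suppose $L\subset J$. The algebra $J_L=J\otimes_kL$, with scalars acting through the second factor, contains
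$$L\otimes_kL=Le\times M.$$
Here $M$ is a quadratic étale $L$-algebra, and $e$ is the elementary idempotent satisfying
$$(\ell\otimes1)e=(1\otimes\ell)e\qquad(\ell\in L).\tag{4}$$
Let $n=f_3(J)_L$.

**Lemma 4.3.**

(a) *The form $Q_e$ on $J_L$ has the same similarity factors as $n$.*

(b) *If $z\in L^\times$ is a value of $n$, then $Q_{xz^\sharp}\cong Q_x$ over $k$ for every $x\in L$.*

*Proof.* (a) Coordinatize $J_L$ with $e=e_{11}$. By (1), $Q_e(y)=\xi_2\xi_3-\gamma\,n(u_1)$ for some $\gamma\in L^\times$. So $Q_e$ is the sum of a zero form and $\mathbb H\perp\langle-\gamma\rangle n$, where $\mathbb H$ is the hyperbolic plane. Apply Witt cancellation.

(b) Let $V=L^\perp\subset J$. We use the Springer form [PR1]. The rule $\ell\cdot y=-\ell\times y$ makes $V$ an 8-dimensional $L$-vector space. The $L$-component of $y^\sharp$ is $-q(y)$, where $q$ is a nondegenerate quadratic form over $L$. Both facts can be read off from (1) after splitting $L$. For $x,\ell\in L$ and $y\in V$,
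$$Q_x(\ell+y)=T_{L/k}(x\ell^\sharp)-T_{L/k}\big(x\,q(y)\big).\tag{5}$$

Consider the decomposition
$$J_L=\big(Le\oplus(1-e)\cdot V_L\big)\oplus M\oplus e\cdot V_L,\qquad V_L=V\otimes_kL .$$
Extend scalars so that $L\otimes L$ becomes the diagonal, with $e=e_{11}$. Then $M$ is spanned by $e_{22}$ and $e_{33}$, and $e\cdot V_L$ becomes $C[23]$. Hence the decomposition is orthogonal for $Q_e$, the first summand is the radical, and $Q_e|_M$ is the norm form $n_M$.

By (4), the map $y\mapsto e\cdot y$ is an $L$-linear bijection $V\to e\cdot V_L$, and $Q_e(e\cdot y)=-q(y)$. Comparing with the proof of (a) gives
$$n_M\perp-q\ \cong\ \mathbb H\perp\langle-\gamma\rangle n.\tag{6}$$

Now consider $z^\sharp=N_{L/k}(z)/z$. It is the norm of the $M$-component of $z\otimes1$, so it is a similarity factor of $n_M$. The element $z$ is a similarity factor of $n$. So is $N_{L/k}(z)$, by Scharlau's norm principle applied to $f_3(J)$. Thus $z^\sharp$ is a similarity factor of $n$ as well. By (6) and Witt cancellation, $\langle z^\sharp\rangle q\cong q$.

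Therefore the second term of (5) keeps its isometry class when $x$ is replaced by $xz^\sharp$. So does the first term, by the substitution $\ell\mapsto z\ell$. ∎

**Proposition 4.4.** *Let $L\subset J$ and $p\in L^\times$, and suppose that $J^{(p)}\cong J$. Then there is $x\in L(t)$, regular at $0$ and $1$, such that*
$$x(0)=1,\qquad x(1)\in k^\times p,\qquad S_x\cong S_{k(t)}.$$

*Proof.* Choose an isomorphism $\psi:J^{(p)}\to J$. It satisfies $N\circ\psi=N(p)N$. The map $i'(\ell)=\psi(p^{-1}\ell)$ is an embedding $L\to J$. By Lemma 4.1, after composing $\psi$ with an automorphism, both $L$ and $i'(L)$ lie in a subalgebra $H(B,\tau)$.

By the Skolem–Noether theorem there is $g\in B^\times$ with $i'(\ell)=g\ell g^{-1}$. (If $K$ is split, apply it in each factor.) Since $\ell$ and $i'(\ell)$ are symmetric, $\lambda=\tau(g)g$ centralizes $L$. It is therefore a symmetric element of $L\otimes K$, that is, $\lambda\in L^\times$.

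We compute $i'(e)\in J_L$ in two ways. By (4) and $g^{-1}=\lambda^{-1}\tau(g)$,
$$i'(e)=p^{-1}\,\psi(e)=\lambda^{-1}\,g\,e\,\tau(g),$$
where $p^{-1}$ and $\lambda^{-1}$ now act as scalars. Lemma 2.1(a) and (c), applied over $L$, give
$$\langle p^\sharp\rangle Q_e\cong Q_{i'(e)}\cong\langle\lambda^\sharp\rangle Q_e .$$
By Lemma 4.3(a), $(p/\lambda)^\sharp$ is a similarity factor of $n$, and hence a value of $n$.

Choose vectors $c_0,c_1$ with $n(c_0)=1$ and $n(c_1)=(p/\lambda)^\sharp$. Take $\lambda(t)=\tau(h(t))h(t)$ from Lemma 4.2, and put
$$z(t)=n\big((1-t)c_0+tc_1\big),\qquad x=\lambda(t)\,z(t)^\sharp .$$
Then $x(0)=1$ and $x(1)=\lambda\,(p/\lambda)^{\sharp\sharp}=N(p/\lambda)\,p$.

Over $k(t)$, Lemma 4.3(b) and Lemma 2.1(c) give
$$Q_x\cong Q_{\lambda(t)}\cong\langle N(\lambda(t))\rangle Q_1 .$$
Since $N(x)=N(\lambda(t))\,N(z(t))^2$, we conclude that $S_x\cong S_{k(t)}$. ∎

## 5. Proof of Theorem A

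The implication (1)⇒(4) is trivial, (4)⇒(2) follows from Springer's theorem, and (2)⇔(3) is Lemma 2.2(b).

Assume (2) and (3), with $J'=J^{(p)}$. If $J$ is reduced, (F1) gives (1). So let $J$ be a division algebra, and put $L=k[p]$.

If $L$ is not a separable cubic field, then $p^3=c\in k^\times$. In that case $p=c\,U_{p^{-1}}1$, and so $J^{(p)}\cong J$.

Otherwise, Lemma 4.1 gives a subalgebra $H(B,\tau)$ of $J$ containing $L$. Let $J^0\supset H(B,\tau)$ be the reduced algebra of Lemma 2.1(d). For every field $F\supset k$ and every invertible $x\in L\otimes F$, the form $S_x$ is the same for $J$ and for $J^0$.

In particular $S_p\cong S$ holds for $J^0$. Since $J^0$ is reduced, Lemma 2.2(b) and (F1) give $(J^0)^{(p)}\cong J^0$. Proposition 4.4, applied to $J^0$, yields $x\in L(t)$ with $x(0)=1$, $x(1)\in k^\times p$ and $S_x\cong S_{k(t)}$.

This last isometry also holds for $J$. Proposition 3.1 now gives
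$$J=J^{(x(0))}\cong J^{(x(1))}\cong J^{(p)}.\qquad∎$$

## 6. Homogeneity

### Proof of Theorem B

By Theorem A, homogeneity and quasi-homogeneity are equivalent.

For the second equivalence it suffices to know that some isotope has hyperbolic $f_5$. This is known [Pe, 4.7], and here is a short proof. In the reduced case take $\Gamma=\mathrm{diag}(1,-1,1)$. In the division case fix a 4-dimensional subspace $W\subset J$. The condition $Q_x|_W=0$ amounts to 10 linear equations on $x\in J$, so it has a nonzero solution. By Lemmas 2.1(b) and 2.2(c), $f_5(J^{(x)})$ is hyperbolic.

The last assertion follows, because every 5-fold Pfister form is the invariant $f_5$ of a reduced Albert algebra. ∎

### Proof of Theorem C(1)

In every characteristic there is an Albert division algebra $J$ with $f_3(J)$ anisotropic. One example is Petersson's algebra of generic matrices; see [PT, Example 4.4].

Both properties persist over the function field of an anisotropic 5-fold Pfister form:

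- This field is a quadratic extension of a purely transcendental one, so $J$ remains a division algebra [GPR, 46.3].
- The form $f_3(J)$ cannot become hyperbolic, by the subform theorem [EKM, §22], since $32>8$.

Both properties also pass to directed unions of fields. Iterating, we reach a field over which they still hold and all 5-fold Pfister forms are hyperbolic. Over this field $J$ is homogeneous by Theorem B, and it is not a first Tits construction by (F2). ∎

### Proof of Theorem C(2)

Let $k=\mathbb C(X,Y,Z)$. By the Tsen–Lang theorem, quadratic forms of dimension greater than 16 over $k$ or $k(t)$ are isotropic. By Theorem B, all Albert algebras over these two fields are homogeneous. It remains to exhibit a division algebra over $k$ that is not a first Tits construction.

Let $\omega$ be a primitive cube root of unity. Put
$$K=k(r),\quad r^2=X,\qquad L=k(\theta),\quad\theta^3=1-X,\qquad \nu=\frac{Y+r}{Y-r},\qquad\mu=\frac{Z+r}{Z-r}.$$
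Let $B$ be the cyclic $K$-algebra generated by $LK$ and $w$, with $w\theta=\omega\theta w$ and $w^3=\nu$. Since $\nu\bar\nu=1$, it has a unitary involution $\tau$ that fixes $L$ and sends $w$ to $w^{-1}$.

Let $f$ be the polynomial of degree at most 2 over $\mathbb C(Y,Z)$ with $f(1)=1$, $f(\omega)=Y$ and $f(\omega^2)=Z$. Put $\ell=f(\theta)$ and $u=\ell^\sharp$. Since $N_B(u)=N_{L/k}(\ell)^2$ and $\mu\bar\mu=1$, we can form
$$J=J\big(B,\tau,u,N_{L/k}(\ell)\,\mu\big).$$

*$J$ is a division algebra.* We have $K=\mathbb C(r,\nu,\mu)$, with $r,\nu,\mu$ algebraically independent. The cyclic extension generated by $\theta$ is defined over $\mathbb C(r)$. Its norms therefore have degree in $\nu$ divisible by 3, so $B$ is a division algebra. Likewise $B$ is defined over $\mathbb C(r,\nu)$, so its reduced norms have degree in $\mu$ divisible by 3. Thus $\mu$ is not a reduced norm, whereas $N_{L/k}(\ell)$ is one. Apply (F3).

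*$J$ is not a first Tits construction.* For $a\in L$, let $t_a$ be the form $m\mapsto T_{L/k}(am^2)$ on $L$. The orthogonal complement of $L$ in $H(B,\tau)$ consists of the elements $mw+w^{-1}\bar m$ with $m\in LK$. On such an element, $S$ takes the value $-T_{L/k}(m\bar m)$. For $b=\sum_{i=0}^2w^im_i$ with $m_i\in LK$, we have $T_B(bu\tau(b))=\sum_i T_{L/k}(u\,m_i\bar m_i)$. So (2) gives
$$S\cong S|_L\perp\langle-1,X\rangle\otimes(t_1\perp t_u\perp t_u\perp t_u).$$

Over $\mathbb C(Y,Z)((X))$ the algebra $L$ splits, and the components of $\ell$ have residues $1,Y,Z$. There $t_1\cong\langle1,1,1\rangle$ and $t_u\cong\langle YZ,Z,Y\rangle$. As $-1$ is a square, $S$ becomes Witt equivalent to
$$\sigma\perp\langle1,X\rangle\otimes\langle1,Y\rangle\otimes\langle1,Z\rangle .$$
The last summand is anisotropic. For a first Tits construction, Lemma 2.2(a) would make $S$ Witt equivalent to $\sigma$. ∎

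Three variables are needed. Over a field of transcendence degree at most 2 over $\mathbb C$, the form $f_3$ is always hyperbolic.

### Proof of Theorem C(3)

If $f_3(J)$ is hyperbolic, then so is $f_5$ of every isotope over every extension field, and Theorem B applies.

Conversely, suppose $f_3(J)=n_C$ is anisotropic. Choose a separable extension $L=k[t]/(\varpi)$ of degree 1 or 3 that reduces $J$. The $\varpi$-adic completion of $F=k(s,t)$ is $\hat F\cong L(s)((\varpi))$. By Springer's theorem $n_C$ is anisotropic over $L$. Considering degrees in $s$ and valuations in $\varpi$ shows that $\langle s,\varpi,s\varpi\rangle\otimes n_C$ is anisotropic over $\hat F$.

The algebra $\mathrm{Her}_3(C_{\hat F},\mathrm{diag}(s,\varpi,1))$ is isomorphic to the $x_0$-isotope of $J_{\hat F}$ for some $x_0$. So $Q_{x_0}$ is nondegenerate and anisotropic on a 24-dimensional subspace $W\subset J_{\hat F}$.

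Choose $x\in J_F$ sufficiently close to $x_0$. Then $x$ is invertible, and $Q_x|_W\cong Q_{x_0}|_W$ by Hensel's lemma. Hence $Q_x$ vanishes on no 4-dimensional subspace. By Lemma 2.2(c) and Theorem B, $J_F$ is not homogeneous. ∎

## 7. Further consequences

An algebraic $k$-group $G$ is *$R$-trivial* if, for every field $F\supset k$ and every $g\in G(F)$, there is a rational map $\mathbb A^1_F\dashrightarrow G_F$ taking the values $1$ at $0$ and $g$ at $1$.

We use the theorem of Alsaody–Chernousov–Pianzola [ACP1] and Thakur [T3] that the structure group $\mathbf{Str}(J)$ of an Albert algebra is $R$-trivial. The group $\mathbf{SO}(S)$ is also $R$-trivial. Indeed, by the Cartan–Dieudonné theorem its points are products of pairs of reflections, and the two vectors defining such a pair can be joined by a line.

### Proof of Theorem D

A group of type $F_4$ has the form $G=\mathbf{Aut}(J)$. It suffices to treat $F=k$. If $k$ is finite, then $G$ is split and $G(k)$ is generated by root subgroups. So assume $k$ is infinite.

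Embed $G$ diagonally in the connected reductive group
$$\mathcal G=\mathbf{Str}(J)\times\mathbf{SO}(S),$$
and let $Y=\mathcal G/G$. The generic fibre of $\mathcal G\to Y$ is a $G$-torsor over $k(Y)$ that induces trivial torsors under $\mathbf{Str}(J)$ and $\mathbf{SO}(S)$. The corresponding Albert algebra is therefore isotopic to $J_{k(Y)}$ and has an isometric quadratic trace. By Theorem A, the torsor is trivial.

So $\mathcal G\to Y$ has a section over a dense open subset of $Y$. On its preimage $\mathcal G_0\subset\mathcal G$ we obtain a morphism $\rho:\mathcal G_0\to G$ with $\rho(ag)=\rho(a)g$ for $g\in G$.

Choose $a\in\mathcal G_0(k)$ by density. Given $g\in G(k)$, choose a rational path $\delta(t)$ in $\mathcal G$ from $1$ to $g$. The points $a$ and $ag$ both lie in $\mathcal G_0$. Hence $\rho(a)^{-1}\rho(a\,\delta(t))$ is a rational path in $G$ from $1$ to $g$. ∎

### Two corollaries

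Albert asked whether every Albert division algebra contains a cyclic cubic subfield. The answer is known to be positive in characteristic 3 and when $k$ contains a primitive cube root of unity (see [T2]), and for homogeneous algebras [PT, Cor. 4.3].

**Corollary 7.1.** *Over any field, an Albert division algebra with hyperbolic $f_5$ contains a cyclic cubic subfield.*

*Proof.* By [T2, §3], every Albert division algebra has an isotope that contains a cyclic cubic subfield and has hyperbolic $f_5$. By Theorem A, this isotope is isomorphic to the given algebra. ∎

The next corollary removes the assumption $\tau=\tau'$ from the classification theorem of [PST].

**Corollary 7.2.** *Let $\operatorname{char}k\ne2,3$, and let $B$ be central simple of degree 3 over a quadratic field extension of $k$. Then $J(B,\tau,u,\mu)\cong J(B,\tau',u',\mu')$ if and only if their invariants $f_3$, $f_5$ and $g_3$ agree.*

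*Proof.* By [T1], equality of $f_3$ and $g_3$ makes the two algebras isotopic. Apply Theorem A. ∎
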